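\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Arithmetic monodromy for families of sections]{Arithmetic monodromy for sections of rationally connected fibrations and for cameral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y\to C$ be a rationally connected fibration over a complex curve and $F$ a semisimple integral local system on a Zariski open subset of $Y$. We study the monodromy on the variable cohomology of $\sigma^*F$ as the section $\sigma$ moves. Once three suitable rational curves have been added to a free section, the monodromy group contains an arithmetic subgroup of the largest semisimple group allowed by the endomorphisms and the duality of $F$. The analogous statement holds modulo every odd prime. The rational curves do not depend on $F$, and nothing is assumed about the singularities or the local monodromy of $F$. For maps from a curve of genus $g$ to projective space, degree $g+3$ suffices, and this is sharp for $g=0$. As an application we show that, for every simple Lie algebra, the Hitchin system twisted by a line bundle of degree at least $g+3$ has arithmetic monodromy on the whole homology of the cameral curve.
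\end{abstract}

\maketitle

\section{Introduction}

\subsection{Monodromy of families of sections}
This paper proves arithmeticity for a large class of monodromy groups, among them those of Hitchin systems. Baraglia \cite{bar} computed the monodromy of the $SL(n)$ and $GL(n)$ Hitchin fibrations by constructing enough vanishing cycles to apply Janssen's classification of vanishing lattices \cite{jan}. Like the computations for hypersurfaces \cite{bea} and elliptic surfaces \cite{lon}, this depends on having Picard--Lefschetz transformations of rank one. For families with more general coefficients, Katz \cite{kat} found the Zariski closure of the monodromy in many cases, and Hall \cite{hal} found the image modulo primes for certain families of quadratic twists. Venkataramana \cite{ven2} proved arithmeticity for cyclic covers of the line with many branch points. Here we allow arbitrary semisimple coefficients.

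A point of the Hitchin base is a section of a bundle with fibre $\mathfrak t/W$. The rational homology of the Hitchin fibre is obtained by pulling back a local system along this section, namely the reflection representation of $W$. This suggests the following general setting. Let $C$ be a smooth connected projective curve of genus $g$ over $\CC$, and let $\pi:Y\to C$ be a morphism from a smooth irreducible variety. Let $k$ be $\QQ$ or $\FF_p$ with $p$ odd.

\begin{definition}
A \emph{coefficient system} is a semisimple local system $F$ of finite dimensional $k$-vector spaces on a dense Zariski open set $Y^\circ\subset Y$, with a perfect pairing $(\ ,\ )$ which is symmetric or alternating. If $k=\QQ$ we require the monodromy of $F$ to preserve a lattice.
\end{definition}

The pairing is no restriction, since any $F$ can be replaced by $F\oplus F^\vee$. Number fields and finite extensions of $\FF_p$ are included by restriction of scalars. To a section $\sigma$ meeting $Y^\circ$ we attach the space
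\[
M=H_1(\sigma^{-1}(Y^\circ),\sigma^*F)/\mathrm{rad}\;\cong\; H^1(C,j_*\sigma^*F),
\]
where $\mathrm{rad}$ is the radical of the intersection form and $j$ is the inclusion of $\sigma^{-1}(Y^\circ)$ in $C$. As $\sigma$ varies in an irreducible family $B$, these spaces form a local system on a dense open subset of $B$. We study its monodromy group $\Gamma\subset GL(M)$.

\subsection{Combs and necks}
A section $\sigma$ is \emph{free} if $\sigma^*T_{Y/C}$ is globally generated and has vanishing $H^1$. A \emph{tooth} is a nonconstant map $\varphi$ from $\PP^1$ to the smooth locus of a fibre such that $\varphi^*T_{Y/C}$ is globally generated. By a \emph{family} of sections or of teeth we mean an irreducible component of the space of free sections or of teeth. A \emph{comb} is a free section, called its handle, with teeth attached. Every comb can be smoothed to a free section. We say that a family $B'$ is obtained from $B$ by \emph{adding a tooth from} $T$ if it contains the smoothings of a comb $\sigma\cup\varphi$ with $\sigma\in B$ and $\varphi\in T$.

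Smoothing replaces the node by a circle, which we call a neck. Our monodromy transformations come from sliding a tooth along a loop in the handle. They take the place of the Picard--Lefschetz transformations, and they exist however singular $F$ may be.

\subsection{Maximal monodromy}
Let $M^{\rm var}=\sum_{\tau\in\Gamma}(\tau-1)M$, and let $H$ be the quotient of $M^{\rm var}$ by the radical of its intersection form. If $\Gamma$ acts semisimply, then $M=M^\Gamma\oplus H$. The algebra $A=\mathrm{End}(F)$ acts on $H$. Let $G$ be the algebraic $k$-group of $A$-linear isometries of $H$, and $G'$ the derived group of its identity component. The group $\Gamma$ acts on $H$ through $G(k)$, and it preserves a lattice when $k=\QQ$.

\begin{definition}
The monodromy is \emph{maximal for} $F$ if the image of $\Gamma$ in $G(k)$ contains
\begin{itemize}
\item[(i)] an arithmetic subgroup of $G'(\QQ)$, when $k=\QQ$;
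\item[(ii)] the commutator subgroup of $G(\FF_p)$, when $k=\FF_p$.
\end{itemize}
A family $B$ has \emph{maximal monodromy} if this holds for every $Y^\circ$, every $k$ and every coefficient system $F$ on $Y^\circ$.
\end{definition}

\subsection{Main results}

\begin{theorem}\label{thmrc}
Let $Y$ be smooth and projective, and suppose that the general fibre of $\pi:Y\to C$ is rationally connected of positive dimension. There is a family of teeth $T$ with the following property. Every family obtained from a family of free sections by adding three or more teeth from $T$ has maximal monodromy.
\end{theorem}

Free sections always exist in this situation, by \cite{ghs} and the smoothing of combs \cite{kol}. The proof also shows that $H$ accounts for almost all of $M$. It is nonzero unless $F$ is constant on the general fibre, and $\dim M-\dim H$ is bounded in terms of $F$ and $T$ alone.

For projective space the teeth can be taken to be lines.

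\begin{theorem}\label{thmpn}
Let $Y=C\times\PP^n$ with $n\ge1$, and let $d\ge g+3$. The family containing the maps $f:C\to\PP^n$ of degree $d$ with $H^1(C,f^*\mathcal O(1))=0$ has maximal monodromy.
\end{theorem}

This fails for $g=0$ and $d=2$; see Remark \ref{remsharp}.

For Hitchin systems the line bundle has to be held fixed. Let $\cc=\CC^r$, with $\CC^*$ acting with positive weights $w_1,\dots,w_r$. Let $\Delta$ be a reduced, nonconstant, weighted homogeneous polynomial on $\cc$. For a line bundle $L$ on $C$ put
\[
\mathcal A_L=\bigoplus_i H^0(C,L^{w_i}),\qquad \mathcal A_L^{\rm reg}=\{a\in\mathcal A_L \mid \Delta(a)\text{ has only simple zeros}\}.
\]
A $\CC^*$-equivariant coefficient system $F$ on $\{\Delta\ne0\}$ can be pulled back along any $a\in\mathcal A_L^{\rm reg}$. So $M$ is defined as a local system on $\mathcal A_L^{\rm reg}$.

\begin{theorem}\label{thmfixed}
Let $L$ be any line bundle of degree $l\ge g+3$, and assume that $w_il\ge 2g+3$ for all $i$. Then the monodromy over $\mathcal A_L^{\rm reg}$ is maximal for every $\CC^*$-equivariant coefficient system on $\{\Delta\neq0\}$.
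\end{theorem}

Now let $\mathfrak g$ be a complex simple Lie algebra, with Cartan subalgebra $\mathfrak t$, roots $\Phi$ and Weyl group $W$. Take $\cc=\mathfrak t/W$ and $\Delta=\prod_{\alpha\in\Phi}\alpha$. Then $\mathcal A_L$ is the Hitchin base, and $\mathcal A_L^{\rm reg}$ parametrises the smooth cameral covers $\widetilde C\to C$ \cite[\S4.7]{ngo}.

\begin{theorem}\label{thmcam}
Suppose that $l=\deg L\ge g+3$; for example, $L=K_C$ and $g\ge5$. Assume that $|W|$ is invertible in $k$. Let $M$ be the kernel of $H_1(\widetilde C,k)\to H_1(C,k)$, and write $M=\bigoplus_{\rho\ne1}\rho\otimes M_\rho$, where $\rho$ runs over the nontrivial irreducible representations of $W$. Then
\[
\dim M_\rho=(2g-2)\dim\rho+l\sum_{\alpha\in\Phi}\operatorname{codim}\rho^{s_\alpha}.
\]
The image of
\[
\pi_1(\mathcal A_L^{\rm reg})\longrightarrow Sp(M)^W=\prod_{\rho\neq1}Sp(M_\rho)
\]
is an arithmetic subgroup if $k=\QQ$, and is the whole group if $k=\FF_p$.
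\end{theorem}

For $\mathfrak g=\mathfrak{sl}_n$, the group computed in \cite{bar} is the projection to the single factor given by the reflection representation. That computation is exact over the integers. We do not determine the index of our arithmetic groups, and we do not treat $L=K_C$ in genus at most $4$.

\subsection{Applications}
\mbox{}

{\bf The Griffiths--Schmid question}. Griffiths and Schmid \cite{gs} asked whether monodromy groups of families of projective varieties are arithmetic. This is false in general. For instance, the mirror quintic family over the thrice punctured line has monodromy of infinite index in $Sp(4,\mathbb Z)$ \cite{brt}. Let $q:X\to Y^\circ$ be any smooth projective morphism and $F=R^iq_*\QQ$. Then $M$ is a subquotient of the cohomology of a smooth projective model of $X\times_{Y,\sigma}C$. By \cite[4.2.6, 4.2.9]{del}, $\Gamma$ acts semisimply and the identity component of its Zariski closure is semisimple. Hence in Theorems \ref{thmrc}--\ref{thmfixed} the group $\Gamma$ is commensurable with an arithmetic subgroup of $G'(\QQ)$, and the question has a positive answer. In particular, the fourfolds obtained by pulling back the mirror quintic family along rational functions of a fixed degree $d\ge3$ have arithmetic monodromy on $M$.

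{\bf Other coefficients on Hitchin bases}. Theorem \ref{thmfixed} applies to every semisimple integral representation of the Artin group of $W$ which kills the full twist, whether or not its image is finite. With weights $(4,6)$ and $\Delta=4a^3+27b^2$, it applies to all symmetric powers of the homology of the fibres of Weierstrass fibrations. With a single weight $n\ge2$, it applies to the cyclic spectral curves $\lambda^n+a_n=0$ over a base curve of any genus.

\subsection{Structure of the paper}
Section \ref{sec2} concerns families of curves which carry the fundamental group of every open set, following Koll\'ar \cite{kol00,kol03}. In Section \ref{sec3} we encode the variable homology in a skew-Hermitian module. In Section \ref{sec4} we construct monodromy transformations from necks, and in Section \ref{sec5} we determine what they generate. The appeal to opposite unipotent radicals in that section follows Venkataramana \cite{ven2}. Eichler transformations and point-pushing were used to prove arithmeticity for finite covers of surfaces by Looijenga \cite{loo} and Salter--Tshishiku \cite{st}. Our task is to realise enough such transformations inside an algebraic family of sections, in which the punctures cannot be moved freely. Theorems \ref{thmrc} and \ref{thmpn} are proved in Section \ref{sec6}, and Theorems \ref{thmfixed} and \ref{thmcam} in Section \ref{sec7}.

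\section{Free sections and Lefschetz families}\label{sec2}

Sections and teeth avoid the critical points of $\pi$, so we may delete these points. From now on $Y$ is quasi-projective, and $\pi$ is smooth and surjective with irreducible general fibre. Open sets are Zariski open and fundamental groups are topological.

We use two standard facts without comment. A dominant morphism of varieties is a topological fibre bundle over a dense open set \cite[Corollaire 5.1]{ver}. The inclusion of a dense open set in a smooth irreducible variety is surjective on $\pi_1$. Consequently, if a dominant morphism of smooth irreducible varieties has at most $\nu$ irreducible components in its general fibre, then its image on $\pi_1$ has index at most $\nu$.

\subsection{Smoothing combs}
A family of sections $B$ and a family of teeth $T$ are smooth varieties. The evaluation maps $B\times C\to Y$ and $T\to Y$, $\varphi\mapsto\varphi(\infty)$, are smooth \cite[II.3]{kol}. Teeth will always be attached at their point $\infty$. Thus combs with one tooth are parametrised by
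\[
\mathcal C(B)=(B\times C)\times_YT.
\]
Both projections are smooth, so every component of $\mathcal C(B)$ dominates both $B\times C$ and $T$.

Let $\mathfrak M$ be the stack of stable maps $h$ to $Y$ which consist of a free section with trees of teeth attached. For such a map $H^1(h^*T_{Y/C})=0$, so every deformation of $\pi\circ h$ lifts to a deformation of $h$. The deformations of $\pi\circ h$ are unobstructed and smooth the nodes independently. Hence $\mathfrak M$ is smooth, and the nodal maps form a normal crossing divisor with one branch for each node; compare \cite[II.7]{kol}. The complement of this divisor is the space of free sections.

Let $D\subsetneq Y$ be closed. We call $h$ \emph{transverse to} $D$ if its nodes map outside $D$, and it meets $D$ only transversally, at points where $D$ is a smooth divisor. This condition is open. By generic smoothness it holds for a general member of $B$, of $T$ and of $\mathcal C(B)$. If $h$ is transverse to $D$ and $\sigma$ is a nearby section, then $\sigma^{-1}(Y\setminus D)$ is obtained from $h^{-1}(Y\setminus D)$ by replacing each node by a circle. Collapsing these circles commutes up to homotopy with the maps to $Y\setminus D$.

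\subsection{Lefschetz families}

\begin{definition}
A family of sections $B$ is \emph{Lefschetz} if, for every dense open $Y'\subset Y$, the map $\pi_1(\sigma^{-1}Y')\to\pi_1(Y')$ is surjective for general $\sigma\in B$. A family of teeth $T$ is \emph{Lefschetz} if, for every such $Y'$, the map $\pi_1(\varphi^{-1}Y')\to\pi_1(Y'_t)$ is surjective for general $\varphi\in T$. Here $t\in C$ is the point over which $\varphi$ lies.
\end{definition}

It is enough to check these conditions for sufficiently small $Y'$. We may therefore assume that $Y'\to\pi(Y')$ is a fibre bundle with connected fibres. The image of the fundamental group is locally constant on a dense open subset of the family. It cannot shrink under a small deformation, since finitely many loops persist. So for each such $Y'$ it is enough to find one member which surjects.

The next two statements are variants of results of Koll\'ar \cite{kol00,kol03}.

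\begin{lemma}\label{lempointed}
Let $X$ and $Z$ be smooth irreducible varieties and $C'$ a smooth connected curve. Let $f:X\times C'\to Z$ be a dominant morphism which contracts $X\times\{t_0\}$ to a point $z_0$, and whose general fibre has at most $\nu$ irreducible components. If $Z'\subset Z$ is an open set containing $z_0$, then for general $b\in X$ the image of $\pi_1(f_b^{-1}Z')$ in $\pi_1(Z')$ has index at most $\nu$.
\end{lemma}
\begin{proof}
After shrinking $X$, the map $f^{-1}(Z')\to X$ is a fibre bundle. The fundamental group of its total space is generated by those of a fibre and of the section $X\times\{t_0\}$. As $f$ contracts the section, the fibre and the total space have the same image in $\pi_1(Z')$.
\end{proof}

\begin{proposition}\label{propteeth}
If the general fibre of $\pi$ is projective and rationally connected of positive dimension, then a Lefschetz family of teeth exists.
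\end{proposition}
\begin{proof}
Let $T_0$ be a family containing a very free rational curve in a general fibre. The map $T_0\times\PP^1\to Y\times_CY$, $(\varphi,s)\mapsto(\varphi(0),\varphi(s))$, is dominant. Let $\nu$ be the number of irreducible components of its general fibre. For a dense open $Y'$, let $i(Y')$ be the index of the image of $\pi_1(\varphi^{-1}Y')$ in $\pi_1(Y'_t)$ for general $\varphi\in T_0$. Lemma \ref{lempointed}, applied to the curves through a general point, gives $i(Y')\le\nu$.

Choose $Y_1$ with $i(Y_1)$ maximal. If $Y'\subset Y_1$, then the image in $\pi_1(Y'_t)$ maps onto the image in $\pi_1(Y_{1,t})$, and so it has the same index. It therefore contains the kernel of $\pi_1(Y'_t)\to\pi_1(Y_{1,t})$.

By \cite[Theorem 1.1]{kol00}, for each dense open subset of a smooth projective rationally connected variety there is a very free rational curve which surjects on its fundamental group. Apply this to $Y_{1,t}$ for general $t$, and let $T_1$ be the family containing the resulting curve. Choose a component of $T_0\times_YT_1$. Its members are nodal unions of two teeth, which are unobstructed. Let $T$ be the family containing their smoothings. Given $Y'\subset Y_1$, the image of the fundamental group of a general such union contains the above kernel and maps onto $\pi_1(Y_{1,t})$. So it is all of $\pi_1(Y'_t)$, and the same holds for a smoothing.
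\end{proof}

\begin{lemma}\label{lemadd}
Let $T$ be Lefschetz.
\begin{enumerate}
\item Any family obtained from $B$ by adding a tooth from $T$ is Lefschetz.
\item If $B$ is Lefschetz, then $\mathcal C(B)$ is irreducible. Hence adding a tooth gives a unique family $B+T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). Let $Y'\to\pi(Y')$ be a fibre bundle with connected fibres, and take a general comb in a component of $\mathcal C(B)$. Its node lies in $Y'$. Its tooth surjects on the fundamental group of the fibre, and its handle on that of $\pi(Y')$. So the comb and its smoothings surject on $\pi_1(Y')$.

(2). Choose $Y'$ over which $B\times C\to Y$ is a fibre bundle. The total space is connected and surjects on $\pi_1(Y')$. So the fibres are connected, and being smooth they are irreducible. Thus $\mathcal C(B)\to T$ has irreducible general fibre. Since every component dominates $T$, there is only one. The last assertion follows because $\mathfrak M$ is smooth.
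\end{proof}

\section{The module $P$}\label{sec3}

In Sections \ref{sec3}--\ref{sec5} we fix Lefschetz families $B$ and $T$ and a coefficient system $F$ on $Y^\circ$. We study the monodromy group $\Gamma$ of $B+2T=(B+T)+T$.

\subsection{Reductions}\label{secred}
The image of $\pi_1(Y^\circ_t)$ in $\pi_1(Y^\circ)$, for general $t$, is a normal subgroup. Its invariants form a sum $F_0$ of isotypic components of $F$, and this is an orthogonal direct summand. Over a dense open set $F_0$ is pulled back from $C$. It therefore contributes a constant summand to $M$ and nothing to $H$. So we assume that $F_0=0$ and $F\ne0$. By self-duality,
\begin{equation}\label{eqnoinv}
F\text{ has neither invariants nor coinvariants under }\pi_1(Y_t^\circ).
\end{equation}

Let $T^\circ\subset T$ consist of the teeth which are transverse to $Y\setminus Y^\circ$ and satisfy $\varphi(\infty)\in Y^\circ$. Choose a dense open $Y'\subset Y^\circ$ such that
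\begin{equation}\label{eqbundle}
T^\circ\to Y\text{ is a fibre bundle over }Y',
\end{equation}
and such that $Y'\to\pi(Y')$ is a fibre bundle with connected fibres. This choice does not involve $B$. From now on \emph{transverse}, without qualification, means transverse to both $Y\setminus Y^\circ$ and $Y\setminus Y'$.

Let $U\subset B+2T$ be the set of transverse sections. The surfaces $\sigma^{-1}(Y')$ form a fibre bundle over $U$, and $\Gamma$ is the image of $\pi_1(U)$. Let $\Sigma$ be the fibre over a basepoint. Additional punctures do not change $M$, so $M=H_1(\Sigma,F)/\mathrm{rad}$. Put $\Pi=\pi_1(Y')$. By Lemma \ref{lemadd} there is an exact sequence
\[
1\longrightarrow K\longrightarrow\pi_1(\Sigma)\longrightarrow\Pi\longrightarrow1 .
\]

\subsection{Cycles which bound in $Y'$}
We also write $F$ for the stalk at the basepoint of $\Sigma$. A loop $\gamma\in K$ defines an $A$-linear map $F\to M$, $u\mapsto[\gamma\otimes u]$, which we again call $\gamma$. This map is additive in $\gamma$. Conjugating $\gamma$ in $\pi_1(\Sigma)$ composes it with the action of an element of $\Pi$, and every element of $\Pi$ occurs in this way.

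Let $V\subset M$ be the sum of the images of these maps, and let $\overline V$ be the quotient of $V$ by its radical. The exact sequence
\[
K^{\rm ab}\otimes_{\mathbb Z[\Pi]}F\longrightarrow H_1(\Sigma,F)\longrightarrow H_1(Y',F)\longrightarrow0
\]
of group homology shows that
\begin{equation}\label{eqV}
V\text{ is the image in $M$ of }\ker\big(H_1(\Sigma,F)\to H_1(Y',F)\big).
\end{equation}
Parallel transport over $U$ commutes with the map to $H_1(Y',F)$. Hence $M^{\rm var}\subset V$, and $\Gamma$ acts on $\overline V$. We will see in Section \ref{sec6} that $\overline V=H$.

\subsection{The skew-Hermitian form}
Let $R\subset\mathrm{End}_k(F)$ be the algebra spanned by $\Pi$. Since $F$ is semisimple, $R$ and $A$ are semisimple and each is the centraliser of the other. Taking adjoints for $(\ ,\ )$ gives an involution $r\mapsto r^*$ of $R$, which inverts the elements of $\Pi$. Define the right $R$-module
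\[
P=\mathrm{Hom}_A(F,\overline V).
\]
As $F$ is a faithful $A$-module, Morita equivalence gives $P\otimes_RF=\overline V$. The loops $\gamma\in K$ span an $R$-submodule whose tensor product with $F$ is all of $\overline V$. They therefore span $P$.

For $\alpha,\beta\in P$ define $\la\alpha,\beta\ra\in\mathrm{End}_k(F)$ by
\begin{equation}\label{eqform}
(u,\la\alpha,\beta\ra u')=\alpha(u)\cdot\beta(u'),
\end{equation}
where the dot is the intersection form. This endomorphism commutes with $A$, so it lies in $R$. The intersection form and $(\ ,\ )$ have opposite symmetries, and therefore
\[
\la\alpha r,\beta s\ra=r^*\la\alpha,\beta\ra s,\qquad\la\beta,\alpha\ra=-\la\alpha,\beta\ra^*.
\]
This form is nondegenerate. Its unitary group $U(P)$ is the group of $A$-linear isometries of $\overline V$. In the next two sections we identify $\Gamma$ with its image in $U(P)$.

\section{Constructing monodromy transformations}\label{sec4}

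\subsection{Necks}
Take a transverse comb in $\mathcal C(B+T)$, and a path in $U$ from the basepoint to a nearby section. The circle which replaces the node transports to a circle in $\Sigma$ that is null-homotopic in $Y'$. After orienting it and joining it to the basepoint, we obtain an element $x\in P$. We call any such $x$ a \emph{neck}. The submodule $xR$ depends only on the circle. Since the circle can be displaced from itself, $\la x,x\ra=0$.

\begin{lemma}\label{lemorbit}
The submodules $xR$, where $x$ is a neck, form a single $\Gamma$-orbit.
\end{lemma}
\begin{proof}
By Lemma \ref{lemadd}, any two transverse combs in $\mathcal C(B+T)$ are joined by a path of transverse combs. Push this path off the boundary divisor of $\mathfrak M$. Transport along the resulting path in $U$ carries one vanishing circle to the other. Together with the two chosen paths it forms the required loop.
\end{proof}

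The circle of a neck cuts $\Sigma$ into a handle side and a tooth side. In the next statement the basepoint, and the path joining it to the circle, lie on the handle side.

\begin{proposition}\label{proppush}
Let $x$ be a neck and let $\gamma\in K$ be a loop on its handle side. There is $\tau\in\Gamma$ such that
\begin{equation}\label{eqpush}
\tau(w)\equiv w+\gamma\la x,w\ra\pmod{xR}\qquad\text{for all }w\in P.
\end{equation}
\end{proposition}
\begin{proof}
Let $\sigma\cup\varphi$ be the comb defining $x$. We may move the basepoint next to the neck, and regard $\gamma$ as a loop in $\sigma^{-1}(Y')$ based at the node. Choose a disc in $Y'$ bounding $\sigma\circ\gamma$. By \eqref{eqbundle} the disc lifts to $T^\circ$, with the basepoint lifting to $\varphi$. The boundary of the lift is a loop of teeth $\varphi_s$ which is contractible in $T^\circ$ and satisfies $\varphi_s(\infty)=\sigma(\gamma(s))$.

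Attaching $\varphi_s$ to $\sigma$ at $\gamma(s)$ gives a loop of combs $h_s$, all transverse to $Y\setminus Y^\circ$. Push it off the boundary divisor of $\mathfrak M$ to a loop of sections $\sigma_s$. These are also transverse to $Y\setminus Y^\circ$, so the loop has a monodromy $\tau\in\Gamma$. Collapsing the neck gives a map of local systems on the circle,
\[
H_1(\sigma_s^{-1}(Y^\circ),F)\longrightarrow H_1(h_s^{-1}(Y^\circ),F),
\]
whose kernel consists of the classes $x\otimes u$.

A class on the right is a pair of homology classes relative to the node, one on the handle and one on the tooth. Their boundaries are $u$ and $-u$ for some $u\in F$. The class on the tooth returns to itself, because the loop $\varphi_s$ is contractible. The handle is fixed while the node travels along $\gamma$, so the class on the handle acquires $\gamma\otimes u$. Thus
\[
\tau(\mu)\equiv\mu+\gamma(u)\pmod{x(F)}\qquad\text{for }\mu\in M.
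\]
Here $u$ is the coefficient with which $\mu$ crosses the neck, so that $x(u')\cdot\mu=\pm(u',u)$ for all $u'\in F$, with a fixed sign. By \eqref{eqform} this is \eqref{eqpush} up to the sign of $\gamma$. Replacing $\gamma$ by its inverse in the construction corrects the sign if necessary.
\end{proof}

\subsection{Two disjoint necks}

\begin{proposition}\label{proptwo}
There are necks $x_1,x_2$ and $R$-submodules $N_1,N_2\subset P$ such that:
\begin{enumerate}
\item[(a)] $x_1,x_2\in N_i\subset x_i^\perp$ for $i=1,2$;
\item[(b)] $N_1+N_2=P$;
\item[(c)] there are $y_1\in N_2$ and $y_2\in N_1$ with $\la x_1,y_1\ra=\la x_2,y_2\ra=1$;
\item[(d)] $N_i$ is spanned over $k$ by elements $\gamma$ for which some $\tau\in\Gamma$ satisfies \eqref{eqpush} with $x=x_i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a general comb in $\mathcal C(B)$. Attach a small deformation of its tooth at a second, nearby point of the handle, and smooth both nodes. This gives a decomposition $\Sigma=\Sigma_0\cup\Theta_1\cup\Theta_2$, where $\Theta_i$ is a punctured disc with boundary $x_i$. Since $B$ and $T$ are Lefschetz, $\pi_1(\Sigma_0)$ surjects onto $\Pi$, and $\pi_1(\Theta_i)$ surjects onto the image of $\pi_1(Y'_t)$. If we keep the $i$-th node and smooth the other, we obtain a transverse comb in $\mathcal C(B+T)$. So $x_i$ is a neck, with handle side $\Sigma_0\cup\Theta_{3-i}$.

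Choose the basepoint and connecting paths in $\Sigma_0$. Let $N_i$ be the $k$-span of the loops in $K$ which lie in $\Sigma_0\cup\Theta_{3-i}$. Conjugation by $\pi_1(\Sigma_0)$ shows that $N_i$ is an $R$-submodule. Now (a) is clear, and (d) is Proposition \ref{proppush}.

For each loop $\delta$ in $\Theta_i$, choose a loop $\delta_0$ in $\Sigma_0$ with the same image in $\Pi$. The elements $\delta\delta_0^{-1}$, together with the loops of $K$ lying in $\Sigma_0$, normally generate $K$. Indeed, the quotient of $\pi_1(\Sigma)$ by them is generated by $\pi_1(\Sigma_0)$, and hence is $\Pi$. Each of these elements lies in $N_1$ or $N_2$, which proves (b).

The loop $\delta\delta_0^{-1}\in N_{3-i}$ crosses $x_i$ twice, in opposite directions. Between the crossings its coefficient is transported along $\delta$. Hence $\la x_i,\delta\delta_0^{-1}\ra$ is $\pm(1-\delta)$, up to right multiplication by an element of $\Pi$. By \eqref{eqnoinv}, the right ideal $I=\la x_i,N_{3-i}\ra$ satisfies $IF=F$. A right ideal of $R$ is generated by an idempotent, so $I=R$. This proves (c).
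\end{proof}

\subsection{Two necks which meet}

\begin{proposition}\label{propmeet}
For every nonzero two-sided ideal $I\subset R$ there are necks $x,x'$ with $\la x,x'\ra I\neq0$.
\end{proposition}
\begin{proof}
Let $\sigma\cup\varphi$ be a general comb in $\mathcal C(B)$. The group $\pi_1(\varphi^{-1}Y')$ is generated by loops around the punctures. By \eqref{eqnoinv}, a small circle $\delta$ around some puncture acts nontrivially on the subsystem $IF$. Two points $b_1,b_2$ divide $\delta$ into arcs $a$ and $a'$. Let $\psi:\PP^1\to\PP^1$ be a double cover branched at $b_1$ and $b_2$, with $\psi(\infty)=\infty$. Then $\sigma\cup(\varphi\circ\psi)$ is a transverse point of $\mathfrak M$.

Slide $b_2$ to $b_1$ along $a$. The comb degenerates, through transverse maps, to a chain consisting of $\sigma$ and two copies of $\varphi$ joined at $b_1$. The vanishing circle is $\psi^{-1}(a)$. Smoothing only the node of this chain which lies on $\sigma$ gives a transverse comb in $\mathcal C(B+T)$. Now smooth that node all along the degeneration. It follows that a smoothing of $\sigma\cup(\varphi\circ\psi)$ lies in $U$, and that the circle $\psi^{-1}(a)$ on it defines a neck $x$. In the same way $\psi^{-1}(a')$ defines a neck $x'$.

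These two circles meet transversally at the two ramification points and nowhere else. The two signs are opposite, since the circles lie on a sphere. Their coefficients are transported from one intersection point to the other along $a$ and $a'$ respectively. Thus $\la x,x'\ra=\pm g_1(1-\delta)g_2$ for some $g_1,g_2\in\Pi$. This is nonzero on $IF$.
\end{proof}

\section{The unitary group}\label{sec5}

\subsection{Eichler transformations}
Let $v\in P$ satisfy $\la v,v\ra=0$, and let $m\in v^\perp$. The endomorphism $\xi_m(w)=m\la v,w\ra+v\la m,w\ra$ is skew-adjoint. We have $\xi_m\xi_{m'}(w)=v\la m,m'\ra\la v,w\ra$, and any product of three such endomorphisms vanishes. The exponential of $\xi_m$ is the \emph{Eichler transformation}
\[
E(v,m)(w)=w+m\la v,w\ra+v\la m,w\ra+\tfrac12v\la m,m\ra\la v,w\ra .
\]
It lies in $U(P)$, and direct calculation gives
\begin{gather}
E(v,m)E(v,m')=E(v,m+m'+\tfrac12v\la m,m'\ra),\qquad E(v,m)^n=E(v,nm),\label{eqprod}\\
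[E(v,m),E(v,m')]=E(v,v\la m,m'\ra),\label{eqcomm}\\
E(vr,m)=E(v,mr^*),\qquad \tau E(v,m)\tau^{-1}=E(\tau v,\tau m)\label{eqconj}
\end{gather}
for $r\in R$ and $\tau\in U(P)$. So $U_v=\{E(v,m)\mid m\in v^\perp\}$ is a nilpotent group.

Call a unipotent element of $U(P)$ \emph{attained} if its $n$-th power lies in $\Gamma$ for some positive integer $n$ invertible in $k$. For $k=\FF_p$ this just means that it lies in $\Gamma$. Put
\[
S(v)=\{m\in v^\perp\mid E(v,m)\text{ is attained}\}.
\]

\begin{lemma}\label{lemS}
The set $S(v)$ is a $k$-subspace, and it contains $v\la m,m'\ra$ whenever $m,m'\in S(v)$. It is preserved by every attained element which fixes $v$.
\end{lemma}
\begin{proof}
The attained elements of $U_v$ form a subgroup. For $k=\QQ$, this is the fact that in a nilpotent group the elements having a power in a given subgroup form a subgroup. The set $S(v)$ is closed under scalars by \eqref{eqprod}, and it contains $v\la m,m'\ra$ by \eqref{eqcomm}. Then \eqref{eqprod} shows that it is closed under addition. By \eqref{eqconj} it is preserved by the stabiliser of $v$ in $\Gamma$. Finally, a unipotent $\tau$ is a polynomial in $\tau^n$ when $n$ is invertible in $k$.
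\end{proof}

\begin{proposition}\label{propfull}
If $x$ is a neck and $v\in xR$, then every element of $U_v$ is attained.
\end{proposition}
\begin{proof}
By Lemma \ref{lemorbit} we may take $x=x_1$, in the notation of Proposition \ref{proptwo}.

We first show that $N_i\subset S(x_i)$. Let $\gamma$ and $\tau$ be as in (d). The isometry $E(x_i,-\gamma)\tau$ has the form $w\mapsto w+x_i\lambda(w)$ with $\lambda(w)\in R$. Since it preserves $\la y_i,w\ra$, we obtain $\lambda(w)=\lambda(y_i)^*\la x_i,w\ra$. Taking $w=y_i$ shows that $c=\lambda(y_i)$ satisfies $c=c^*$. Therefore
\[
\tau=E(x_i,\gamma+\tfrac12x_ic),
\]
and so $N_i\subset S(x_i)+x_iR$. On $x_i^\perp$ the form is unchanged by adding elements of $x_iR$. Lemma \ref{lemS} thus gives $x_i\la m,m'\ra\in S(x_i)$ for all $m,m'\in N_i$. With $m=x_{3-i}$ and $m'=y_{3-i}r$ this reads $x_ir\in S(x_i)$. Hence $N_i\subset S(x_i)$.

Now let $v\in x_1R$. By \eqref{eqconj} we have $N_1\subset S(v)$. Let $m\in N_2\cap v^\perp$. The element $E(x_2,m)$ is attained and fixes $v$, so it preserves $S(v)$. Moreover
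\[
E(x_2,m)(y_2)\equiv y_2+m\pmod{x_2R}.
\]
Both $y_2$ and $x_2R$ lie in $N_1$, so $m\in S(v)$. By (a) and (b), $v^\perp=N_1+(N_2\cap v^\perp)$. Therefore $S(v)=v^\perp$.
\end{proof}

\subsection{Generation}
We need the following two results on opposite unipotent radicals.

\begin{theorem}\label{thmgen}
Let $\mathbf G$ be a connected semisimple group which is almost simple over $k$. Let $\mathbf U^+$ and $\mathbf U^-$ be the unipotent radicals of two opposite proper parabolic $k$-subgroups.
\begin{enumerate}
\item \emph{(Raghunathan \cite{rag}, Venkataramana \cite{ven1}; see \cite[\S3]{loo} for this form.)} If $k=\QQ$ and $\mathbf G$ has real rank at least two, then any arithmetic subgroups of $\mathbf U^+(\QQ)$ and $\mathbf U^-(\QQ)$ together generate an arithmetic subgroup of $\mathbf G(\QQ)$, provided that they preserve a common lattice in a faithful representation.
\item \emph{(Borel--Tits \cite[6.2]{bot}.)} The groups $\mathbf U^\pm(k)$ generate $\mathbf G(k)^+$, the subgroup generated by the $k$-points of the unipotent radicals of all parabolic $k$-subgroups.
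\end{enumerate}
\end{theorem}

\begin{proposition}\label{propbig}
If $k=\QQ$, then $\Gamma$ contains an arithmetic subgroup of the derived group of the identity component of $U(P)$. If $k=\FF_p$, then $\Gamma$ contains the commutator subgroup of $U(P)$. The same statements hold for $[\Gamma,\Gamma]$.
\end{proposition}
\begin{proof}
Write $R=\prod R_i$ as the product of its minimal $*$-stable two-sided ideals. Then $P$ is the orthogonal sum of the modules $P_i=PR_i$, and $U(P)=\prod U(P_i)$. Let $\mathbf G_i$ be the derived group of the identity component of $U(P_i)$. It is the restriction of scalars of a form of a special linear, symplectic or special orthogonal group.

The elements $x_1,x_2,y_1,y_2$ show that $P_i$ contains a free hyperbolic $R_i$-module of rank four. So $\mathbf G_i$ has $k$-rank at least two. The orthogonal type occurs only when the involution of $R_i$ is symplectic. In that case $R_i$ has even degree, so the orthogonal group is in at least eight variables. Thus $\mathbf G_i$ is almost simple over $k$ in every case.

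By Proposition \ref{propmeet} there are necks $x,x'$ such that $xR_i$ and $x'R_i$ are not orthogonal. Choose simple submodules $vR\subset xR_i$ and $v'R\subset x'R_i$ which are not orthogonal. They are totally isotropic and, being simple, dual to each other. Their stabilisers in $\mathbf G_i$ are therefore opposite proper parabolic subgroups.

The unipotent radical of the first consists of the isometries acting trivially on $vR$, $v^\perp/vR$ and $P/v^\perp$. We check that its group of $k$-points is $U_v$. Every linear map from $P/v^\perp$ to an $R$-module has the form $w\mapsto m\la v,w\ra$, because $R$ is semisimple. So, after multiplication by an element of $U_v$, such an isometry takes the form $w\mapsto w+vr\la v,w\ra$. The map $w\mapsto vr\la v,w\ra$ is then skew-adjoint, and the isometry is $E(v,\frac12vr)$. The same applies to $v'$.

By Proposition \ref{propfull}, all elements of $U_v$ and $U_{v'}$ are attained. Suppose that $k=\QQ$. An arithmetic subgroup of $U_v$ is finitely generated and nilpotent, and each of its elements has a power in $\Gamma$. So it meets $\Gamma$ in a subgroup of finite index, and likewise for $U_{v'}$. Since $\Gamma$ preserves a lattice, Theorem \ref{thmgen}(1) shows that $\Gamma$ contains an arithmetic subgroup of each factor $\mathbf G_i(\QQ)$. These groups have finite abelianisation \cite{mar}, which gives the statement for $[\Gamma,\Gamma]$.

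If $k=\FF_p$, Theorem \ref{thmgen}(2) shows that $\Gamma$ contains $\prod\mathbf G_i(k)^+$. The factor $\mathbf G_i(k)^+$ is $SL$, $SU$ or $Sp$ in at least four variables, or $\Omega$ in at least eight, over a finite field of odd order. It is perfect, and it is the commutator subgroup of $U(P_i)$.
\end{proof}

\section{Proof of the main theorem}\label{sec6}

\begin{theorem}\label{thmmain}
If $B$ and $T$ are Lefschetz, then $B+2T$ has maximal monodromy. The space $H$ and the conclusion are unchanged if $\Gamma$ is replaced by any subgroup containing $[\Gamma,\Gamma]$. When \eqref{eqnoinv} holds, $H=\overline V$.
\end{theorem}
\begin{proof}
By \S\ref{secred} we may assume \eqref{eqnoinv}. The subgroups found in Proposition \ref{propbig} have no invariants in $\overline V$, and so by duality no coinvariants. Hence the inclusion $M^{\rm var}\subset V$ induces a surjection $M^{\rm var}\to\overline V$. Its kernel is the radical of $M^{\rm var}$. Thus $H=\overline V$ and $G=U(P)$, and Proposition \ref{propbig} says that the monodromy is maximal. The argument applies equally to any subgroup of $\Gamma$ containing $[\Gamma,\Gamma]$.
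\end{proof}

Under \eqref{eqnoinv}, Proposition \ref{proptwo} gives $\dim H\ge4\operatorname{rank}F$, and \eqref{eqV} gives $\dim M-\dim H\le2\dim H_1(Y',F)$. This justifies the comments following Theorem \ref{thmrc}.

\begin{proof}[Proof of Theorem \ref{thmrc}]
Take $T$ from Proposition \ref{propteeth}. By Lemma \ref{lemadd}, every family reached after adding at least one tooth is Lefschetz. Apply Theorem \ref{thmmain} to the last two teeth.
\end{proof}

We treat projective spaces and Hitchin bases together. Let $\cc$ be as in the introduction, allowing $\cc=0$. For $n\ge1$ put
\[
Z=\big(\cc\times(\CC^{n+1}\setminus0)\big)/\CC^*,\qquad Y=C\times Z.
\]
Thus $Z$ is the total space of $\bigoplus\mathcal O(w_i)$ over $\PP^n$. A section of $Y$ is given by a triple $(L,s,a)$. Here $s$ is a tuple of $n+1$ sections of $L$ without common zero, and $a\in\mathcal A_L$. If $H^1(L)=0$, then also $H^1(L^{w_i})=0$, and the Euler sequence shows that the section is free.

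For $d\ge g+1$, a general line bundle of degree $d$ is nonspecial and base point free. So the triples with $L$ nonspecial of degree $d$ form a dense open subset of a family $B_d$. Let $T$ be the family of teeth of degree one.

\begin{lemma}\label{lemlinear}
Let $d\ge g+1$. The families $B_d$ and $T$ are Lefschetz, and $B_d+T=B_{d+1}$. Every prime divisor of $Y$ is met by a general member of $B_d$.
\end{lemma}
\begin{proof}
Fix a general $L$ and a point $y_0\in Y$ over $t_0\in C$. Let $X$ be the variety of pairs $(s,a)$ as above whose value at $t_0$ is a fixed representative of $y_0$. It is a nonempty open subset of an affine space. Since $h^0(L)\ge2$, some section of $L$ vanishes at $t_0$ and not at a general point $t$. So evaluation at $t$ is a surjective affine map on this affine space. Hence $X\times C\to Y$ is dominant with irreducible general fibre. Taking $y_0$ in a given open set, Lemma \ref{lempointed} shows that $B_d$ is Lefschetz.

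For $T$, use the same construction with $(\PP^1,\mathcal O(1))$ in place of $(C,L)$. Evaluation is then surjective at every $t\ne t_0$, so $X\times\PP^1\to Z$ has irreducible general fibre. By semicontinuity, a smoothing of a comb with nonspecial handle has a nonspecial line bundle. Hence $B_d+T=B_{d+1}$.

Finally, take $y_0$ on a given prime divisor. Some member of $X$ meets the divisor without lying in it, and such an intersection persists under deformation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpn}]
Take $\cc=0$ and apply Theorem \ref{thmmain} to $B_d=B_{d-2}+2T$.
\end{proof}

\begin{remark}\label{remsharp}
One tooth does not suffice in Theorem \ref{thmmain}. Let $C=\PP^1$, $n=1$, $d=2$ and $\zeta=e^{2\pi i/5}$. Let $F$ be the local system on $\CC^*\subset\PP^1$ with stalk $\QQ(\zeta)$, monodromy $\zeta$ and pairing $\mathrm{tr}(u\bar u')$. Then $H\cong\QQ(\zeta)^2$ and $G'(\mathbb R)\cong SU(1,1)^2$. At one of the two places the monodromy is hypergeometric with weights $(\frac25,\frac25,\frac35,\frac35)$. Its projective image there is commensurable with the triangle group $(5,\infty,\infty)$, and so is discrete \cite{dm}. An arithmetic subgroup of $G'(\QQ)$ has dense image in each factor. So the monodromy is not maximal.
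\end{remark}

\section{Application to the Hitchin fibration}\label{sec7}

\subsection{Fixing the line bundle}
Assume the hypotheses of Theorem \ref{thmfixed}. Let $J=\mathrm{Pic}^l(C)$ and choose a Poincar\'e bundle. The spaces $\mathcal A_L$ form a vector bundle $\mathcal A\to J$, and the sets $\mathcal A_L^{\rm reg}$ form an open subset $\mathcal A^{\rm reg}$. Its complement $\mathcal D$ is a hypersurface, being pulled back from the cone over the locus of nonreduced divisors on $C$. Locally over $J$ it has a reduced equation $\Psi$, which is weighted homogeneous along the fibres, of degree $e$ say. The next lemma is what allows $L$ to be arbitrary rather than general.

\begin{lemma}\label{lemreduced}
For every $L\in J$, the restriction $\Psi_L$ of $\Psi$ to $\mathcal A_L$ is nonzero and reduced.
\end{lemma}
\begin{proof}
Let $\mathcal I\subset\mathcal A\times C$ be the reduced variety of points $(L,a,t)$ such that $\Delta(a)$ vanishes to order at least two at $t$. It maps properly onto $\mathcal D$. In local trivialisations it is the preimage, under the jet map $(a(t),a'(t))$, of
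\[
Q=\{(c,c')\in\cc\times\cc\mid\Delta(c)=0,\ d\Delta_c(c')=0\}.
\]
Since $\Delta$ is reduced, $Q$ has pure codimension two. Since $w_il\ge2g+3$, the space $\mathcal A_L$ surjects onto the $1$-jets at any two distinct points. It follows that the fibre $\mathcal I_L$ has pure dimension $\dim\mathcal A_L-1$, so $\Psi_L\ne0$. It also follows that the points of $\mathcal A_L$ with more than one preimage in $\mathcal I_L$ have codimension at least two.

A general point $a$ of a component of $\mathcal D\cap\mathcal A_L$ therefore has a unique preimage, which is a general point of a component of $\mathcal I_L$. Its jet is a smooth point of $Q$. So at this point $\mathcal I$ is smooth and $\mathcal I\to J$ is a submersion. By generic smoothness, $\mathcal I_L\to\mathcal A_L$ is an immersion there. Hence $\mathcal I\to\mathcal A$ is an immersion transverse to $\mathcal A_L$. By properness, $\mathcal D$ is smooth at $a$ and transverse to $\mathcal A_L$. Thus $\Psi_L$ vanishes simply at $a$.
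\end{proof}

\begin{proposition}\label{propcomm}
For every $L\in J$, the image of $\pi_1(\mathcal A_L^{\rm reg})$ in $\pi_1(\mathcal A^{\rm reg})$ contains the commutator subgroup.
\end{proposition}
\begin{proof}
The map $\mathcal A^{\rm reg}\to J$ is smooth and surjective with connected fibres. For such a map, the fundamental group of a general fibre surjects onto the kernel of $\pi_1(\mathcal A^{\rm reg})\to\pi_1(J)$ \cite[Lemma 1.5]{nor}. This proves the claim for general $L$.

For arbitrary $L$, consider polynomial maps $\ell:\CC\to\mathcal A_L$ whose $i$-th component has degree at most $w_i$. Apply Lemma \ref{lempointed} to those with a fixed value $\ell(0)\in\mathcal A_L^{\rm reg}$. It shows that $\pi_1(\ell^{-1}\mathcal A_L^{\rm reg})\to\pi_1(\mathcal A_L^{\rm reg})$ is surjective for general $\ell$.

By Lemma \ref{lemreduced}, for general $\ell$ the polynomial $\Psi_L\circ\ell$ has the maximal possible degree $e$ and has simple roots. So for $(L',\ell')$ close to $(L,\ell)$, the two punctured lines are isotopic as curves mapping to $\mathcal A^{\rm reg}$. Choose $L'$ and $\ell'$ general. Then the image of $\pi_1(\mathcal A_L^{\rm reg})$ contains a conjugate of the image of $\pi_1(\mathcal A_{L'}^{\rm reg})$, and the claim follows.
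\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfixed}]
Use the variety $Y=C\times Z$ of Section \ref{sec6}, with $n=1$. Being equivariant, $F$ descends to the open subset $\{\Delta\ne0\}$ of $Y$. The variety of triples $(L,s,a)$ with $L$ nonspecial maps dominantly, with irreducible fibres, to both $B_l$ and $\mathcal A$. The space $M$ depends only on $(L,a)$. So $B_l=B_{l-2}+2T$ and $\mathcal A^{\rm reg}$ have the same monodromy group $\Gamma$. By Proposition \ref{propcomm}, the monodromy group over $\mathcal A_L^{\rm reg}$ contains $[\Gamma,\Gamma]$. Now apply Theorem \ref{thmmain}.
\end{proof}

\subsection{Cameral curves}

\begin{proof}[Proof of Theorem \ref{thmcam}]
The weights on $\cc=\mathfrak t/W$ are at least two, so Theorem \ref{thmfixed} applies. The $W$-cover $\mathfrak t^{\rm reg}\to\{\Delta\ne0\}$ is $\CC^*$-equivariant. Let $F$ be the local system associated to the augmentation ideal of $k[W]$, with its standard symmetric form. Then $M$ is the space in the statement, and $A$ is the image of $k[W]$.

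Every irreducible complex representation of $W$ is defined over $\QQ$ and is orthogonal. Modulo primes not dividing $|W|$, these representations remain absolutely irreducible, distinct and orthogonal. Hence the group of $A$-linear isometries of $M$ is $\prod_{\rho\ne1}Sp(M_\rho)$. An orbit $O\subset\Phi$ contributes $l|O|$ branch points, with local monodromy conjugate to $s_\alpha$ for $\alpha\in O$. The formula for $\dim M_\rho$ follows by taking Euler characteristics.

It remains to prove that $H=M$. By Theorem \ref{thmmain} it is enough to show that $V=M$ for the family $B_l$. Put
\[
\widetilde Y=C\times\big((\mathfrak t\times(\CC^2\setminus0))/\CC^*\big),
\]
so that $Y=\widetilde Y/W$. Let $\widetilde Y'\to Y'$ and $\widetilde\Sigma\to\Sigma$ be the induced $W$-covers. The map $H_1(\Sigma,F)\to H_1(Y',F)$ is the sum of the nontrivial isotypic parts of $H_1(\widetilde\Sigma,k)\to H_1(\widetilde Y',k)$.

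The variety $\widetilde Y$ is a vector bundle over $C\times\PP^1$, and $W$ acts trivially on its first homology. So $H_1(Y',F)$ lies in the kernel of $H_1(\widetilde Y',k)\to H_1(\widetilde Y,k)$. This kernel is spanned by meridians of the prime divisors in $\widetilde Y\setminus\widetilde Y'$. By Lemma \ref{lemlinear}, a general section meets every prime divisor in $Y\setminus Y'$, and it does so transversally. Hence each of these meridians is the image of a loop around a puncture of $\widetilde\Sigma$. Such loops lie in the radical of the intersection form. Every class in $H_1(\Sigma,F)$ can therefore be changed by an element of the radical so that it vanishes in $H_1(Y',F)$. By \eqref{eqV}, $V=M$.
\end{proof}

\end{document}
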